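\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,slashed}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Hy}{\mathbb H}
\newcommand{\bA}{\bm A}\newcommand{\bj}{\bm j}\newcommand{\al}{\bm\alpha}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}\newcommand{\gm}{\mathfrak m}\newcommand{\gn}{\mathfrak n}
\newcommand{\kk}{\mathsf k}\newcommand{\ee}{\mathrm e}\newcommand{\eps}{\varepsilon}
\newcommand{\tQ}{\widetilde Q}\newcommand{\od}{{\rm od}}\newcommand{\dg}{{\rm d}}
\newcommand{\ul}{{\rm ul}}\newcommand{\ext}{{\rm ext}}\newcommand{\PV}{{\rm PV}}
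\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Dynamical stability of Dirac's vacuum]{Dynamical stability of the
Pauli-Villars-regulated Dirac vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Dirac's vacuum is asymptotically stable for the time-dependent
Maxwell equations coupled to the Pauli-Villars-regulated Dirac sea, in three space
dimensions. If the linear dielectric function has no zero, every small compactly
supported external current of Gevrey class $21/20$ generates a global smooth
solution. The field disperses and finitely many pairs are created. The pairs
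scatter with a logarithmic phase, produced by their own Coulomb field with the
renormalized charge. We assume no symmetry and use no momentum cut-off.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A conserved four-current $\bj_\ext$ which acts for a finite time in a bounded region
of empty space produces the retarded solution of $\Box\bA=4\pi e^2\bj_\ext$. Here
$\Box=\partial_t^2-\Delta$, and the elementary charge $e$ is absorbed in the
four-potential $\bA$. The wave travels to infinity and leaves nothing behind.

In Dirac's vacuum the equations become
\begin{equation}\label{eq:main}
\boxed{\Box\bA=4\pi e^2\big(\bj_\PV[\bA]+\bj_\ext\big),\qquad\partial_\mu A^\mu=0,}
\end{equation}
where $\bj_\PV[\bA]$ is the regularized current of a Dirac sea evolving in the
potential $\bA$. This current depends nonlinearly on the whole past of $\bA$. The
wave creates real pairs. These radiate, annihilate, and carry a long-range Coulomb
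field which acts back on the sea. We ask whether the vacuum settles down after the
source has been switched off.

Gravejat, Hainzl, Lewin and S\'er\'e~\cite{GHLS} solved the time-independent version
of~\eqref{eq:main} for small sources. They showed that the free vacuum is stable in
the sense that it is a saddle point of the static action. The static theory was
developed further in~\cite{GLS,BM}. For the dynamics, Hainzl, Lewin and
Sparber~\cite{HLS} constructed global solutions in a model without photons and with a
momentum cut-off; see also~\cite{Mo}. Linearized back-reaction equations are studied
in~\cite{MP,GMMPS}, and the linear stability of the semiclassical Maxwell-Dirac system
is pointed out in~\cite{GMMPS}. For a single spinor and no sea, small solutions of the
Maxwell-Dirac system are global and obey modified scattering~\cite{FST,HIS,CL}.
Nonlinear stability of a non-relativistic Fermi gas was first proved by Lewin and
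Sabin~\cite{LS}. We know of no earlier global result in three space dimensions for
the nonlinear coupling of a Dirac sea to the full Maxwell field.

Our main result (Theorem~\ref{thm:main}) gives global solutions of~\eqref{eq:main} for
small sources, and describes both the field and the sea at large times. It follows
from an estimate on the linear medium (Theorem~\ref{thm:lin}) and an estimate on the
nonlinear response of the sea (Theorem~\ref{thm:nl}), both global in time.

We use Klainerman's hyperboloidal foliation~\cite{Kl}. In these coordinates the mass
grows exponentially. A normal form, in the spirit of~\cite{Ne,LM,DDMS}, then separates
the virtual pairs from the real ones. The field and the real pairs interact
resonantly, with a strength which does not decay. We control this interaction by a
smoothing estimate of Kato type~\cite{Ka} for the restriction of a kernel to the
diagonal (Lemma~\ref{lem:smooth}). Estimates of this kind for Schr\"odinger
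equations are in~\cite{KM,CHP}. The remaining loss of derivatives is absorbed by
Gevrey norms with decreasing radius, a device familiar from Landau damping~\cite{MV}.

\section{Main results}

\subsection{The Pauli-Villars-regulated vacuum current}

We take $\hbar=c=1$. As in~\cite{PV,GHLS}, we fix masses and coefficients with
\begin{equation}\label{eq:PV}
1=m_0<m_1<m_2,\qquad c_0=1,\qquad \sum_{j=0}^2c_j=\sum_{j=0}^2c_jm_j^2=0.
\end{equation}
For $\bA=(V,A)$ let $D_{m,\bA}=\al\cdot(-i\nabla-A)+V+m\beta$. Let $P_j$ be the negative
spectral projector of $D_{m_j,0}$. All potentials and currents will be supported in
the cone $\cC=\{t\ge1+|x|\}$. For smooth $\bA$, the sea evolves by
\[
i\partial_t\gamma_j=[D_{m_j,\bA},\gamma_j],\qquad\gamma_j|_{t=0}=P_j,
\]
and its current is
\begin{equation}\label{eq:jPV}
\bj_\PV[\bA](t,x)=\lim_{x'\to x}\sum_{j=0}^2c_j\tr_{\C^4}\big[(1,\al)\,(\gamma_j(t)-P_j)(x,x')\big].
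\end{equation}
We use two classical facts about this definition.

The first is that the two-point function of $\gamma_j$ has Hadamard form~\cite[Sec.~2]{SZ}.
Up to a smooth function, it is obtained by applying $i\slashed\nabla+m_j$ to an
asymptotic series $V_0/\sigma+\sum_{k\ge1}V_k\sigma^{k-1}\log\sigma$. Here $\sigma$ is the squared
Minkowski distance, and $V_k$ is smooth, commutes with $\gamma^5$, and is a polynomial of
degree $k$ in $m_j^2$. Only the part of the kernel of $\gamma_j$ which commutes with $\gamma^5$
enters~\eqref{eq:jPV}. In this part,~\eqref{eq:PV} cancels the terms $k=0,1$. What remains
is continuous on every spacelike hypersurface, and its value on the diagonal does
not depend on the hypersurface. Thus $\bj_\PV$ is a linear combination of
Hadamard-renormalized currents. It is smooth, conserved~\cite[Prop.~4.1]{Za},
Poincar\'e covariant and supported in $\cC$. By charge conjugation it is odd in $\bA$.

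The second fact is the formula for the linear response~\cite{PV},
\cite[Sec.~5.2]{GR}, whose static case is~\cite[Thm.~2.1]{GHLS}. In Lorenz gauge,
\begin{equation}\label{eq:linresp}
\frac{d}{d\eps}\bj_\PV[\eps\bA]\Big|_{\eps=0}=-\frac1{4\pi}M(\Box)\Box\bA,
\end{equation}
where functions of $\Box$ are always taken in the retarded sense and
\[
M(z)=-\frac2\pi\sum_{j=0}^2c_j\int_0^1u(1-u)\log\big(m_j^2+u(1-u)z\big)\,du .
\]
The function $M$ is holomorphic and bounded on $\C\setminus(-\infty,-4]$. We assume that
\begin{equation}\label{eq:H}
\inf_{z\in\C\setminus(-\infty,-4]}|1+e^2M(z)|>0 .
\end{equation}
This holds whenever $e^2\sup|M|<1$. Some condition of this kind is needed, since a
non-real zero gives exponentially growing plane waves. We set
\[
\zeta=\big(1+e^2M(0)\big)^{-1}=\Big(1+\frac{2e^2}{3\pi}\log\Lambda\Big)^{-1},
\qquad\log\Lambda=-\sum_jc_j\log m_j,
\]
so that $\zeta e^2$ is the renormalized coupling constant.

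\subsection{Hyperboloidal coordinates and function spaces}

Let $\Hy$ be the unit hyperboloid, with distance $d$ and origin $o=(1,0)$. We write
\[
(t,x)=\tau y,\qquad y\in\Hy,\qquad\tau=\ee^\eta,
\]
and a dot stands for $\partial_\eta$. The cone $\cC$ becomes $\{d(o,y)\le\eta\}$. From now on
$\nabla,\dv,\curl,\Delta$ act on $\Hy$, and $\kk=(-\Delta-1)^{1/2}$.

We take components in an orthonormal frame whose time axis is $y$. We multiply
potentials by $\tau$, fields by $\tau^2$, currents by $\tau^3$ and spinors by $\tau^{3/2}$. The
potential becomes $a=(a_0,\vec a)$, with $\cE=-\dot{\vec a}-\nabla a_0$ and $\cB=\curl\vec a$.
A current $J=(J_0,\vec J)$ is conserved when $\dot J_0+\dv\vec J=0$. Maxwell's equations
keep their usual form. The Lorenz condition reads $\dot a_0+2a_0+\dv\vec a=0$, and then
$\Box\bA=\bm J$ reads
\begin{equation}\label{eq:wave}
\ddot a_0+2\dot a_0-\Delta a_0=J_0,\qquad
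\ddot{\vec a}+(\curl^2-\nabla\dv)\vec a-2\nabla a_0=\vec J .
\end{equation}
With $D=-i\al\cdot\nabla$ the Dirac operator of $\Hy$, the Dirac equation reads
\begin{equation}\label{eq:dirac}
i\dot\psi=(D+m_j\tau\beta+\slashed a)\psi,\qquad\slashed a=a_0-\al\cdot\vec a .
\end{equation}
Restricting solutions to the hyperboloids turns $\gamma_j$ and $P_j$ into orthogonal
projectors $\gamma_j(\eta)$ and $P_j(\eta)$ on $L^2(\Hy,\C^4)$; see Lemma~\ref{lem:U}. We denote the
Hilbert-Schmidt norm by $\|\cdot\|_2$.

We fix the numbers
\[
\delta=10^{-3},\qquad\kappa=\tfrac12+\delta,\qquad\nu=\tfrac3{10},\qquad s=\tfrac{21}{20},
\]
and, for some $\varrho_0>0$, the weights
\[
\varrho(\eta)=\varrho_0\exp(\tau^{-\delta}),\qquad\ell_n(\eta)=1+n\tau^{-\delta}.
\]
Let $Z^I$ denote a word of length $|I|$ in the six generators of the Lorentz group. It
acts on fields by Lie derivatives and on operators by commutators. For a Lorentz
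invariant norm $\mathfrak h$, which may depend on $\eta$, we set
\[
[f]_{L^q\mathfrak h,\theta}=\sum_{n\ge0}\frac1{(n!)^s}\max_{|I|=n}
\big\|\varrho^n\ell_n^{-\theta}Z^If\big\|_{L^q(\R_+,d\eta;\mathfrak h)} .
\]
We call $\theta$ the \emph{loss}. Let $\|f\|_{H^l_\ul}=\sup_y\|f\|_{H^l(B(y,1))}$ and
$\Pi N=\int_0^\eta\ee^{\eta'-\eta}\vec N(\eta')\,d\eta'$. Our two norms are
\begin{align*}
\|N\|_\cY&=[\tau^{-\kappa}N]_{L^2L^2,0}+[\tau^\nu\Pi N]_{L^2L^2,\frac12},\\
\|a\|_\cX&=[a]_{L^\infty H^1_\ul,\frac12}+[\tau^{-\delta}a]_{L^\infty H^1,\frac12}
+[\tau^{-\kappa}\ddot a]_{L^2L^2,\frac12}+[\tau^{-\kappa}(a,\dot a)]_{L^\infty(H^1\times L^2),-\frac12}.
\end{align*}
So a current may grow, provided that its spatial part decays after averaging in
time. The space $\cY$ is the closure of the smooth conserved currents of finite norm
supported in $\cC$. The space $\cX$ is defined likewise from Lorenz-gauge potentials.
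Implicit constants depend only on $e,m_1,m_2,\varrho_0$.

\subsection{Linear and nonlinear response}

\begin{theorem}[The linear medium]\label{thm:lin}
Assume~\eqref{eq:H}.

\noindent$(i)$ The operator $\cG=\Box^{-1}(1+e^2M(\Box))^{-1}$ is bounded from $\cY$ to $\cX$.

\noindent$(ii)$ Let $a=\cG N$. Then $\sup_\eta\|Z^I(\cE,\cB)\|_{L^2([\eta,\eta+1]\times\Hy)}\le C_I\|N\|_\cY$.
There are $\Phi\in H^2(\Hy)$ and a solution $(\cE_+,\cB_+)\in L^\infty L^2$ of the source-free
Maxwell equations such that
\begin{equation}\label{eq:scatt}
\int_0^\infty\tau^{1/2}\big\|\big(\zeta N_0+\Delta\Phi,\ a_0-\Phi,\ \cE+\nabla\Phi-\cE_+,\ \cB-\cB_+\big)\big\|_{L^2}^2\,d\eta
\lesssim\|N\|_\cY^2 .
\end{equation}
\end{theorem}

\begin{theorem}[The nonlinear response of the sea]\label{thm:nl}
There is $\eps_1>0$ with the following properties.

\noindent$(i)$ There is an analytic map $\cN:\{\|a\|_\cX<\eps_1\}\to\cY$ with
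$\|\cN(a)\|_\cY\lesssim\|a\|_\cX^3$ such that, for smooth $a$,
\[
\bj_\PV[\bA]=-\frac1{4\pi}M(\Box)\Box\bA+\cN(a).
\]

\noindent$(ii)$ For smooth $a$ in this ball, $\gamma_j=\gamma_j^{\rm ad}+Q_j$, where $\gamma_j^{\rm ad}(\eta)$ is an
orthogonal projector determined by $a(\eta)$ and $\dot a(\eta)$, and
\[
\tau\|\gamma_j^{\rm ad}-P_j\|+\|Q_j\|_2\lesssim\|a\|_\cX .
\]
With $\vartheta_j=m_j\tau\beta+\int_0^\eta a_0$, the operators $\ee^{i\vartheta_j}Q_j\ee^{-i\vartheta_j}$ converge in
Hilbert-Schmidt norm to some $Q_j^\infty$ as $\eta\to\infty$. In the sense of distributions,
\[
\cN_0(\eta+\cdot,y)\to\sum_jc_j\tr_{\C^4}\big[\beta(Q_j^\infty)^2\big](y,y).
\]
\end{theorem}

The projector $\gamma_j^{\rm ad}$ describes the polarized sea, and $\frac12\|Q_j\|_2^2$ is the
expected number of real pairs relative to it.

\subsection{Solutions to the time-dependent Maxwell equations}

After a time translation, any compactly supported source is supported in the
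interior of $\cC$.

\begin{theorem}[Asymptotic stability of Dirac's vacuum]\label{thm:main}
Assume~\eqref{eq:PV} and~\eqref{eq:H}. Fix a compact set in the interior of $\cC$ and
$L_0>0$. There are $\varrho_0,\eps_0,C>0$ with the following property. Let $\eps\le\eps_0$ and let
$\bj_\ext$ be a conserved current supported in this set, with
\[
|\partial^k\bj_\ext|\le\eps L_0^{|k|}(|k|!)^s\qquad\text{for all multi-indices }k .
\]

\noindent$(i)$ Equation~\eqref{eq:main} has a solution $\bA\in C^\infty(\R^{1+3})$ supported in $\cC$,
with $\|a\|_\cX\le C\eps$. It is the only such solution in a fixed ball of $\cX$.

\noindent$(ii)$ The Cartesian components $F$ of the field satisfy
\[
|F(t,x)|\le\frac{C\eps}{(t^2-|x|^2)^{4/5}}\quad\text{in }\cC,\qquad
\sup_{T\ge1}\int_T^{2T}\sup_{y\in\Hy}|\tau^2F(\tau y)|^2\,\frac{d\tau}\tau\le C\eps^2 .
\]

\noindent$(iii)$ The field is asymptotic to a free wave plus a Coulomb field. That is,
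there are $\Phi\in H^2(\Hy)$ and a source-free Maxwell field $(\cE_+,\cB_+)\in L^\infty L^2$ with
\[
\int_0^\infty\tau^{1/2}\big\|(\cE+\nabla\Phi-\cE_+,\ \cB-\cB_+)\big\|_{L^2}^2\,d\eta\le C\eps^2 .
\]

\noindent$(iv)$ For all $\eta$ we have $\tau\|\gamma_j^{\rm ad}-P_j\|+\|Q_j\|_2\le C\eps$. The limits
\[
Q_j^+=\lim_{\tau\to\infty}\ee^{i(m_j\tau\beta+\Phi\log\tau)}\,Q_j\,\ee^{-i(m_j\tau\beta+\Phi\log\tau)}
\]
exist in Hilbert-Schmidt norm, and
\begin{equation}\label{eq:Phi}
\boxed{-\Delta\Phi(y)=4\pi\zeta e^2\sum_{j=0}^2c_j\tr_{\C^4}\big[\beta(Q_j^+)^2\big](y,y).}
\end{equation}
\end{theorem}

The sum in~\eqref{eq:Phi} is the charge density of the outgoing particles as a function
of their four-velocity $y$. The rate $\tau^{-2}$ in $(ii)$ is $t^{-1}$ near the light cone,
as for a free wave, and $t^{-2}$ inside, as for the field of receding charges.

\begin{proof}
The generators $Z$ have affine coefficients, so $|Z^I\bj_\ext|\le\eps C^{|I|+1}(|I|!)^s$.
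Hence, for small $\varrho_0$, we have $\|\bj_\ext\|_\cY\le C\eps$, and the translates
$\bj_\ext(\cdot-h)$ depend smoothly in $\cY$ on small $h\in\R^4$. By Theorem~\ref{thm:nl}, for
smooth small $a$, equation~\eqref{eq:main} is equivalent to
\[
a=\cG N,\qquad N=4\pi e^2\big(\bj_\ext+\cN(\cG N)\big).
\]
By Theorems~\ref{thm:lin} and~\ref{thm:nl}, the right-hand side is a contraction on a
small ball of $\cY$. Its fixed point $N$ has norm $O(\eps)$ and is analytic in $\bj_\ext$.

The Picard iterates are smooth, and they are built by operations which commute with
translations. So $N(\cdot-h)$ is the fixed point for the source $\bj_\ext(\cdot-h)$. It
therefore depends smoothly on $h$ in $L^2_{\rm loc}$. Thus $N$ and $\bA$ are smooth, which
proves $(i)$.

The boost to the frame of $y$ gives $|F|\lesssim\tau^{-2}\ee^{d(o,y)}|(\cE,\cB)|$. So $(ii)$ follows
from~\eqref{eq:KS} and~\eqref{eq:derived} below and from Theorem~\ref{thm:lin}$(ii)$.
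Statement $(iii)$ is contained in~\eqref{eq:scatt}. That estimate also shows that
$\int_0^\eta(a_0-\Phi)$ converges in $L^2$, so $\exp(i\int_0^\eta(a_0-\Phi))$ converges strongly to a
multiplication by a phase. Now $(iv)$ follows from Theorem~\ref{thm:nl}$(ii)$. Comparing the
two expressions for the limit of $N_0$ gives~\eqref{eq:Phi}.
\end{proof}

\begin{remark}
The masses $m_1,m_2$ are fixed throughout. We do not treat large sources, nor sources
of finite regularity. The exponents $21/20$ and $4/5$ have not been optimized.
\end{remark}

It remains to prove Theorems~\ref{thm:lin} and~\ref{thm:nl}. Section~\ref{sec:Z} collects
properties of the norms, and Section~\ref{sec:lin} treats the linear medium.
Section~\ref{sec:free} contains estimates on the free sea, which are applied in
Section~\ref{sec:nl}.

\section{Estimates involving Lorentz derivatives}\label{sec:Z}

We have $|\nabla f|\lesssim|f|+\sum|Zf|$ pointwise: use boosts near $o$ and in the radial
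direction, and rotations otherwise. Since $\nabla$ commutes with $Z$, it follows that
$\|f\|_{H^l}\lesssim\sum_{|I|\le l}\|Z^If\|_{L^2}$. In the $n$-th term of a norm $[\,\cdot\,]$, each additional
derivative thus costs a factor $(1+n)^s$.

Let $\mathcal O=\{g\in SL_2(\C):d(go,o)\le1\}$. The image of Haar measure on $\mathcal O$ under
$g\mapsto gy$ is carried by the shell $|d(o,\cdot)-d(o,y)|\le1$. Its density at $y'$ is
proportional to the fraction of the sphere of radius $d(o,y)$ about $y'$ which lies in
$B(o,1)$. This fraction is $O(\ee^{-2d(o,y)})$, so
\begin{equation}\label{eq:avg}
\int_{\mathcal O}|f(gy)|^2dg\lesssim\min\big\{\|f\|_{L^2_\ul}^2,\ \ee^{-2d(o,y)}\|f\|_{L^2}^2\big\}.
\end{equation}
The group has dimension six. Sobolev's inequality on $\mathcal O$ therefore gives
\begin{equation}\label{eq:KS}
|f(y)|\lesssim\sum_{|I|\le4}\min\big\{\|Z^If\|_{L^2_\ul},\ \ee^{-d(o,y)}\|Z^If\|_{L^2}\big\}.
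\end{equation}

Let $T$ be a Lorentz covariant $p$-linear map. We write $\|T\|\preceq\prod_k\|f_k\|_{\mathfrak h_k}$ if,
for \emph{each} index $i$,
\[
\|T(f_1,\dots,f_p)\|\le C^p\,\|f_i\|_{\mathfrak h_i}\prod_{k\ne i}\sum_{|I|\le L}\|Z^If_k\|_{\mathfrak h_k},
\]
with $C,L$ independent of $p$ and $\eta$. We call $f_i$ the \emph{rough} factor. Finitely many
such estimates can be composed, at the price of increasing $L$.

\begin{lemma}[Products]\label{lem:prod}
If $\|T\|_{\mathfrak h}\preceq\prod\|f_k\|_{\mathfrak h_k}$ and $\theta\in\{0,\frac12\}$, then
\[
[T]_{L^q\mathfrak h,\theta}\le C^p\max_i\,[f_i]_{L^{q_i}\mathfrak h_i,\theta}\prod_{k\ne i}[f_k]_{L^{q_k}\mathfrak h_k,\frac12},
\]
where $\sum1/q_k=1/q$ and the exponents may be chosen separately for each $i$.
\end{lemma}

\begin{proof}
Apply Leibniz' rule to $Z^IT$ with $|I|=n$. The terms with $n_k$ derivatives on $f_k$ have
total weight $\binom n{n_1,\dots,n_p}^{1-s}\prod_k\varrho^{n_k}(n_k!)^{-s}$. Take as rough factor one with
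the largest $n_i$. The multinomial coefficient is then at least $\prod_{k\ne i}2^{n_k}$. Its
negative power absorbs the factors $(1+n_k)^{sL+1/2}$, which pay for $L$ derivatives and
for the loss of $f_k$. We conclude by $\ell_n\ge\ell_{n_i}$ and H\"older's inequality.
\end{proof}

For $\eta\ge\eta'$ and fixed $c>0$, let $k_n(\eta,\eta')=\ee^{-c(\eta-\eta')}(\varrho(\eta)/\varrho(\eta'))^n$.

\begin{lemma}[Time integrals]\label{lem:time}
For $p>0$ and $\theta\in\R$, uniformly in $n$,
\[
k_n^p\Big(\frac{\ell_n(\eta')}{\ell_n(\eta)}\Big)^\theta\lesssim1,\qquad
\int_0^\eta k_n^p\,d\eta'\lesssim\frac1{\ell_n(\eta)},\qquad
\int_{\eta'}^\infty k_n^p\,d\eta\lesssim\frac1{\ell_n(\eta')}.
\]
Hence retarded convolution with $\ee^{-c\eta}$ lowers the loss by $1$ from $L^2$ to $L^2$, and
by $\frac12$ from $L^2$ to $L^\infty$.
\end{lemma}

\begin{proof}
Let $h=\ell_n(\eta')-\ell_n(\eta)\ge0$ and $t=\eta-\eta'$. Then $k_n=\ee^{-ct-h}$, while
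$1\le\ell_n(\eta')/\ell_n(\eta)\le1+h$ and $ct+h\gtrsim\ell_n(\eta')\min(t,1)$. This gives the three bounds.
The last claim follows from Schur's test and the Cauchy-Schwarz inequality.
\end{proof}

\begin{lemma}[Intermediate norms]
For $a\in\cX$,
\begin{equation}\label{eq:derived}
[\tau^{-\frac14-\delta}a]_{L^\infty H^1,0}+[\tau^{-\frac13-\delta}\dot a]_{L^\infty H^{1/4},\frac12}\lesssim\|a\|_\cX .
\end{equation}
\end{lemma}

\begin{proof}
The first weight is the geometric mean of the second and fourth weights in $\|a\|_\cX$.
Next let $f$ be the part of $Z^Ia$ with spatial frequency of order $\lambda\ge1$, and use
\[
\|\dot f(\eta)\|_{L^2}\lesssim h^{-1}\|f\|_{L^\infty([\eta-h,\eta];L^2)}+h^{1/2}\|\ddot f\|_{L^2([\eta-h,\eta];L^2)}
\]
with $h=\lambda^{-2/3}\tau^{-1/3}$. Both $h^{-1}\lambda^{-1}\tau^\delta$ and $h^{1/2}\tau^\kappa$ equal $\lambda^{-1/3}\tau^{1/3+\delta}$.
The weight $\varrho^n\ell_n^{-1/2}$ is non-increasing, and it remains to sum over dyadic $\lambda$.
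\end{proof}

\section{Proof of Theorem~\ref{thm:lin}}\label{sec:lin}

Set $\gm=(1+e^2M)^{-1}$ and $\gm_1(z)=(\gm(z)-\zeta)/z$, so that
\begin{equation}\label{eq:Gsplit}
\cG=\zeta\Box^{-1}+\gm_1(\Box).
\end{equation}
All operators in this section commute with $Z^I$. By density we may take $N$ smooth.
The subscripts $T$ and $L$ denote the transverse and longitudinal parts in $L^2(\Hy)$.

\subsection{The dielectric operator}

\begin{lemma}\label{lem:diel}
Let $J=\gm(\Box)N$ and $J'=\gm_1(\Box)N$. For every non-increasing weight $\omega(\eta)>0$,
\[
\|\omega\tau^{-\kappa}(J,J')\|_{L^2L^2}\lesssim\|\omega\tau^{-\kappa}N\|_{L^2L^2}.
\]
\end{lemma}

\begin{proof}
Computing the integral in $M$ shows that, from either side, $M$ continues analytically
across the cut, except at the points $-4m_j^2$. There it is a holomorphic function of
$(z+4m_j^2)^{1/2}$. By~\eqref{eq:PV}, $M^{(l)}(z)=O(|z|^{-2-l}\log|z|)$ at infinity. So~\eqref{eq:H} and
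Cauchy's formula give
\[
\gm(z)=1+\int_4^\infty\frac{\varpi(r)}{z+r}\,dr,\qquad\gm_1(z)=-\int_4^\infty\frac{\varpi(r)}{r(z+r)}\,dr .
\]
The density $\varpi$ is smooth apart from three square-root singularities, and it is a
symbol of order $-3/2$ at infinity. The Fourier transform $\cK$ of $\varpi$, or of $\varpi/r$,
therefore satisfies
\begin{equation}\label{eq:K}
|\cK(t)|\lesssim(1+|t|)^{-3/2},\qquad|\cK'(t)|\lesssim|t|^{-3/2}.
\end{equation}

\emph{Reduction to two dimensions.} For a conserved source, $(\Box+r)^{-1}$ is obtained by
adding $r\tau^2a$ to the left-hand sides of~\eqref{eq:wave}. Hence functions of $\Box$ act as
the same functions of $\tau^{-2}(\partial_\eta^2+\xi^2)$ on
\[
\phi=\tau^{-2}\vec N_T\ \ (\xi=|\curl|)\qquad\text{and on}\qquad
\phi=\tau^{-1}(-\Delta)^{-1/2}N_0\ \ (\xi=\kk).
\]
In the second case, conservation gives $\|\vec N_L\|_{L^2}=\|\partial_\eta(\tau\phi)\|_{L^2}$. By the spectral
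theorem we may regard $\xi$ as the Fourier variable of a coordinate $\chi\in\R$. With
$u=\tau\ee^\chi$ and $v=\tau\ee^{-\chi}$ the operator becomes $4\partial_u\partial_v$. For $\omega=1$, the two norms to be
controlled are
\[
\iint(uv)^{1-\kappa}|\phi|^2du\,dv,\qquad
\iint(uv)^{-\kappa}\big(|\phi|^2+|u\partial_u\phi|^2+|v\partial_v\phi|^2\big)du\,dv,
\]
for $\phi$ supported in $u,v>0$. After a Fourier transform in $v$, the operators
$(\gm-1)(4\partial_u\partial_v)$ and $\gm_1(4\partial_u\partial_v)$ become convolutions in $u$. Up to constants, their
kernels are $L^1$-normalized dilates of $\cK(\pm u)1_{u>0}$. The same holds with $u,v$ exchanged.

\emph{The first norm.} These convolutions are dominated by the maximal function. So they
are uniformly bounded for the Muckenhoupt weight $|u|^{2-2\kappa}$~\cite[Ch.~V]{St}, since
$0<2-2\kappa<1$. Interpolating with the weight $|v|^{2-2\kappa}$ gives the claim.

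\emph{The second norm.} A bounded causal operator on $L^2$ remains bounded when a
non-increasing weight is inserted, by the layer-cake formula. This handles the term
$|\phi|^2$, and the weight $v^{-\kappa}$ in the term $|u\partial_u\phi|^2$. By symmetry and scaling it remains
to prove
\[
\|u^{1-\kappa/2}\partial_u(\cK1_{>0}*\phi)\|_{L^2}\lesssim\|u^{1-\kappa/2}\phi'\|_{L^2}+\|u^{-\kappa/2}\phi\|_{L^2}.
\]
Split $\phi$ smoothly into pieces $\phi_\rho$ supported in $[\rho/2,2\rho]$, with $\rho$ dyadic. Let $n_\rho$ be the
right-hand side for $\phi_\rho$. On $u\le8\rho$, Young's inequality gives the bound $Cn_\rho$. For
$u\ge8\rho$, we put the derivative on either factor and use~\eqref{eq:K}:
\[
|\partial_u(\cK1_{>0}*\phi_\rho)|\lesssim u^{-3/2}\min(\|\phi_\rho'\|_{L^1},\|\phi_\rho\|_{L^1})\lesssim u^{-3/2}\rho^{\kappa/2}n_\rho .
\]
The weighted norm on $u\sim\rho'$ is thus $O((\rho/\rho')^{\kappa/2}n_\rho)$, and Schur's test applies.

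Finally, by causality the estimate holds on every interval $[0,\eta_1]$. To see this, extend
$\phi$ past $\eta_1$ by zero in the first case, and by reflection and a cut-off in the second.
The layer-cake formula then inserts $\omega$.
\end{proof}

\subsection{The Maxwell propagator}

The retarded potential of a conserved current $J$ is $\int_0^\eta\cS(\eta-\eta')\vec J(\eta')\,d\eta'$.
By~\eqref{eq:wave} and the gauge condition, $a=\cS(t)g$ is given by
\begin{gather*}
\vec a_T=\frac{\sin(t|\curl|)}{|\curl|}g_T,\qquad
\vec a_L=-\nabla\Delta^{-1}(\dot a_0+2a_0),\\
a_0=\Delta^{-1}\Big(1-\ee^{-t}\cos t\kk-\ee^{-t}\frac{\sin t\kk}\kk\Big)\dv g .
\end{gather*}
Thus $\cS(0)=0$ and
\begin{equation}\label{eq:energy}
\|\dot\cS(t)g\|_{H^l}+(1+t)^{-1}\|\cS(t)g\|_{H^{l+1}}\lesssim\|g\|_{H^l}.
\end{equation}
The growth in $t$ disappears locally: if $g$ is supported in $B(o,\rho)$, then
\begin{equation}\label{eq:huygens}
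\|\cS(t)g\|_{H^1_\ul}\lesssim(1+\rho)\|g\|_{L^2}.
\end{equation}
Indeed, $\dot\cS(t)g$ is the retarded potential of a current supported in $\{0\}\times B(o,\rho)$. By
the strong Huygens principle in Minkowski space, it vanishes unless $|d(o,y)-t|\le\rho$.
Integrating~\eqref{eq:energy} in time gives the bound in $L^2_\ul$. The formulas above bound
$\nabla a_0$, $\dv\vec a$ and $\curl\vec a$ in $L^2$, and local elliptic regularity
gives~\eqref{eq:huygens}.

\subsection{End of the proof}

By~\eqref{eq:Gsplit}, $a=\zeta a^0+a^1$. Here $a^0$ is the potential of $N$, and $a^1=\tau^{-2}J'$ is
the potential of $J-\zeta N$. The last term of $\|a\|_\cX$ is bounded by~\eqref{eq:energy} and
Lemmas~\ref{lem:diel} and~\ref{lem:time}.

For the other terms, fix $I$ with $|I|=n$, replace $N$ by $Z^IN$, and set
\[
\gn=\sum_{l=0}^2(1+n)^{-sl}\Big(\tau^{-\kappa}\|(N,J,J')\|_{H^l}+(1+n)^{-1/2}\tau^\nu\|\Pi N\|_{H^l}\Big).
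\]
By Lemma~\ref{lem:diel}, $\sum_n(n!)^{-s}\max_I\|\varrho^n\gn\|_{L^2}$ is bounded by the $\cY$-norm of the
original current. We claim that, with $\tau'=\ee^{\eta'}$,
\begin{align}
\|a\|_{H^1_\ul}+\tau^{-\delta}\|a\|_{H^1}&\lesssim(1+n)\int_0^\eta\tau'^{-\delta}\gn(\eta')\,d\eta',\label{eq:cl1}\\
\tau^{-\kappa}\|a\|_{H^2}&\lesssim(1+n)^{3/2}\int_0^\eta\ee^{-(\eta-\eta')/4}\tau'^{-3\delta}\gn(\eta')\,d\eta'.\label{eq:cl2}
\end{align}

Let $\tau_n=(1+n)^{1.98}$. Let $\chi$ be a smooth cut-off in $\tau/\tau_n$, equal to $1$ for $\tau\le\tau_n$ and to
$0$ for $\tau\ge2\tau_n$. Since $\vec N=(1+\partial_\eta)\Pi N$, we have
\[
\vec N=g+\dot h,\qquad g=\chi\vec N+(1-\chi+\dot\chi)\Pi N,\qquad h=(1-\chi)\Pi N .
\]
Both functions are supported in $\cC$, and
\begin{align*}
\|g\|_{L^2}+\|h\|_{H^1}&\lesssim\big(\tau_n^{\kappa+3\delta}+(1+n)^{s+\frac12}\tau_n^{3\delta-\nu}\big)\tau^{-3\delta}\gn
\lesssim(1+n)\tau^{-3\delta}\gn,\\
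\tau^{-\kappa}(\|g\|_{H^1}+\|h\|_{H^2})&\lesssim\big((1+n)^s\tau_n^{3\delta}+(1+n)^{2s+\frac12}\tau_n^{3\delta-\nu-\kappa}\big)\tau^{-3\delta}\gn
\lesssim(1+n)^{\frac32}\tau^{-3\delta}\gn .
\end{align*}
We have $a^0=\int_0^\eta(\cS(\eta-\eta')g+\dot\cS(\eta-\eta')h)\,d\eta'$. So the claim for $a^0$ follows
from~\eqref{eq:energy} and~\eqref{eq:huygens}. For $a^1$ it follows from~\eqref{eq:energy} when
$\tau\le\tau_n$. When $\tau\ge\tau_n$, we compare $a^1(\eta)$ with its mean over $[\eta-\tau^{-1},\eta]$. Using
$a^1=\tau^{-2}J'$ for the mean and~\eqref{eq:energy} for $\dot a^1$, we get
\[
\|a^1\|_{H^l}\lesssim\tau^{-1}\int_0^\eta\|(N,J,J')\|_{H^l}\,d\eta'\le\tau^{-1}(1+n)^{sl}\int_0^\eta\tau'^\kappa\gn\,d\eta' .
\]
Taking $l=1,2$ completes the proof of the claim.

The substitution $x=\tau'^{-\delta}$ shows that
\[
(1+n)^2\int_0^\eta\tau'^{-2\delta}\big(\varrho(\eta)/\varrho(\eta')\big)^{2n}d\eta'\lesssim\ell_n(\eta).
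\]
So~\eqref{eq:cl1} and the Cauchy-Schwarz inequality bound the first two terms of $\|a\|_\cX$.
Next, $(1+n)^{3/2}\tau^{-3\delta}\le\ell_n^{3/2}$, and $\|\ddot a\|_{L^2}\lesssim\|J\|_{L^2}+\|a\|_{H^2}$ by~\eqref{eq:wave}. So
\eqref{eq:cl2} and Lemma~\ref{lem:time} bound the third term. This proves $(i)$.

For $(ii)$, note that $\tau^{2-\kappa}a^1\in L^2H^1$ and $\tau^{-\kappa}\ddot a^1\in L^2L^2$. Hence
$\tau^{1-\kappa}\dot a^1\in L^2L^2$, and $a^1$ is negligible in~\eqref{eq:scatt}. Let $(\cE^0,\cB^0)$ be the field of
$a^0$. The pair $(\cE^0+\Pi N,\cB^0)$ solves the Maxwell evolution equations with source
$(-\Pi N,\curl\Pi N)\in\tau^{-\nu}L^2L^2$. It is therefore within $O(\tau^{-\nu})$ of a free solution, which
is the sum of a transverse wave and a static gradient. Moreover,
\[
N_0=-\dv\Big(\Pi N+\int_0^\eta\Pi N\Big)
\]
differs from $N_\infty=-\dv\int_0^\infty\Pi N$ by an element of $\tau^{-\nu}L^2L^2$. Set
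$\Phi=\zeta(-\Delta)^{-1}N_\infty$. Gauss' law identifies the static gradient. The first equation
in~\eqref{eq:wave} is exponentially damped, so $\tau^\nu(\zeta a_0^0-\Phi)\in L^2L^2$. This
proves~\eqref{eq:scatt}. The same argument applied to $Z^IN$ gives the bound on $Z^I(\cE,\cB)$.\qed

\section{The free Dirac sea on hyperboloids}\label{sec:free}

We fix one mass $m=m_j$, drop the index, and set
\[
\mu=m\tau,\qquad K=(D^2+1)^{1/2},\qquad E=(D^2+\mu^2)^{1/2},\qquad w=(KE)^{1/2}.
\]
For an operator $X$ we write
\[
\Omega X=EX+XE,\qquad X_\dg=\tfrac12(X+\beta X\beta),\qquad X_\od=X-X_\dg,
\]
and $\|X\|_\cW^2=\|wX\|_2^2+\|Xw\|_2^2$. Note that $\tau^{1/2}\le w\le E$ and $0\le\dot w\le w/2$. The weight
$w$ is strong enough for Lemma~\ref{lem:smooth}, and it grows slowly enough for $\kappa$ to be
close to $1/2$.

A \emph{coefficient} is an operator built from $D$ and $\beta$ by functional calculus, which is
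bounded together with all its $\eta$-derivatives. Coefficients commute with $K$, $E$ and
the Lorentz group.

We shall also view $\Hy$ as a Lie group, through the half-space model. In a
left-invariant orthonormal frame, $\al$ and $\beta$ are constant matrices, and
\begin{equation}\label{eq:frame}
D^2=\kk^2+\mathsf L
\end{equation}
with $\mathsf L$ a left-invariant operator of first order.

\subsection{Diagonalization}

Let $U_0$ be the Foldy-Wouthuysen rotation, so that $U_0^*(D+\mu\beta)U_0=\beta E$ and
$|U_0-1|\lesssim K/E$.

\begin{lemma}\label{lem:U}
Restriction of free solutions to a hyperboloid is unitary from $L^2(\R^3,\C^4)$ onto
$L^2(\Hy,\C^4)$. There is a unitary coefficient $U$ such that
\[
U^*(i\partial_\eta-D-\mu\beta)U=i\partial_\eta-\beta E,\qquad U^*PU=P_-:=\frac{1-\beta}2,
\]
and $\|E(U-U_0)\|\lesssim1$. In particular,
\begin{equation}\label{eq:U-1}
\|(U-1)K^{-1}\|+\|(U-1)w^{-1}\|\lesssim\tau^{-1}.
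\end{equation}
\end{lemma}

\begin{proof}
At a fixed value of $|D|$ the equation is a $2\times2$ system. Say that a matrix has type $k$
if it is $O(\mu E^{-1-k})$ together with all its $\eta$-derivatives. For $k\ge1$ its integral over
$[\eta,\infty)$ is then $O(E^{-k})$. Conjugation by $U_0$ gives the Hamiltonian $\beta E$ plus an
off-diagonal term of type $0$. An off-diagonal term $r$ of type $k$ is removed, up to
terms of type $k+1$, by conjugating with $\exp(-\beta r/2E)$. After $k\ge1$ steps we reach
$\beta E+h+r$, with $h$ diagonal of type $1$ and $r$ of type $k$. We remove $h$ by
$\exp(i\int_\eta^\infty h)$. We remove the conjugated remainder $r$ by the solution of
\[
i\dot U'=[\beta E,U']+rU',\qquad U'(\infty)=1,
\]
which satisfies $\partial_\eta^n(U'-1)=O(E^{n-k})$. The product $U$ of all these factors
intertwines the two evolutions and tends to $1$ as $\eta\to\infty$. These two properties
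determine $U$. So $U$ does not depend on $k$, and all its derivatives are bounded.

A free solution with Fourier transform in $C_c^\infty$ decays rapidly outside a cone
$|x|\le vt$ with $v<1$. Charge conservation then shows that restriction is isometric. By
finite propagation speed, its range contains $C_c^\infty(\Hy)$. If the solution has energy of
sign $\pm$, stationary phase gives $\|(\beta\mp1)\psi(\eta)\|_{L^2}\to0$. Since $U\to1$ strongly, this
means that $\beta U^*\psi=\pm U^*\psi$. Hence $U^*PU=P_-$.
\end{proof}

Solutions in the potential $\bA$ agree with free solutions outside $\cC$. Thus $\gamma(\eta)$ is
obtained by transporting $\gamma(0)=P(0)$ with the flow of~\eqref{eq:dirac}.

\subsection{Multilinear estimates}

For an operator $X$ we define the current $\bj(X)=(j_0,\vec j)$ by
\begin{equation}\label{eq:jX}
\int(b_0j_0-\vec b\cdot\vec j)=\lim_{t\to0}\tr\big(\slashed b\,\ee^{-tD^2}UXU^*\big),\qquad b\in C_c^\infty,
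\end{equation}
whenever the limit exists in the sense of distributions in $(\eta,y)$. The heat kernel is
an approximate identity which commutes with $\gamma^5$. So the discussion
after~\eqref{eq:jPV} shows that $\bj_\PV$ is the limit in~\eqref{eq:jX} with $UXU^*$ replaced by
$\sum c_j(\gamma_j-P_j)$.

The Plancherel density of $D$ is a multiple of $\lambda^2+\frac14$~\cite{CH}. If $g_1,g_2$ are positive
and non-increasing, then $g_1(\lambda)g_2(\lambda')\le(g_1g_2)(\lambda)+(g_1g_2)(\lambda')$. For a multiplication
operator $f$ we obtain
\begin{equation}\label{eq:KSS}
\|g_1(|D|)\,f\,g_2(|D|)\|_2^2\lesssim\|f\|_{L^2}^2\int_0^\infty(g_1g_2)^2(1+\lambda^2)\,d\lambda .
\end{equation}
Taking $E^{-1}$ and $w^{-1}$, we deduce by duality that
\begin{equation}\label{eq:trace}
\|\bj(X)\|_{L^2}\lesssim\tau^{-1/2}\min\{\|EXw\|_2,\|wXE\|_2\}.
\end{equation}

A \emph{divisor} is a map $X\mapsto E^k(\Omega^{-k-k'-1}X)E^{k'}$ with integers $k,k'\ge0$. Only finitely
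many will occur. Since $\dot E=(\mu/E)^2E$, the $\eta$-derivative of a divisor is a sum of
divisors multiplied by coefficients. For $0<c<1$, the function $x^{k+c}(1+x)^{-k-k'-1}$ is
Schwartz in $\log x$. So every divisor can be written as
\begin{equation}\label{eq:mellin}
X\mapsto\int_\R E^{-c+it}XE^{c-1-it}\varphi(t)\,dt,\qquad\varphi\in L^1(\R).
\end{equation}

A \emph{monomial} of degree $p$ and order $l$ is an operator built from $p$ matrix-valued
multiplication operators $f_1,\dots,f_p$, using products, coefficients and $l$ divisors. We
let $\|f_i\|_*$ be the norm in $H^1$, $H^{1/4}$ or $L^2$, according as $f_i$ lies under no divisor,
one divisor, or at least two. Below there are $O(p)$ coefficients and divisors.

\begin{lemma}\label{lem:mono}
Let $T$ be a monomial of order $l$. Then
\begin{align}
\|fX\|_\cW+\|Xf\|_\cW&\preceq\|f\|_{H^1_\ul}\|X\|_\cW,\label{eq:m1}\\
\|TX\|_2+\|XT\|_2&\preceq\tau^{-l}\|X\|_2\textstyle\prod\|f_i\|_{L^2},\label{eq:m2}\\
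\|ETX\|_2+\|XTE\|_2&\preceq\tau^{1-l}\|X\|_2\textstyle\prod\|f_i\|_*&&(l\ge1),\label{eq:m3}\\
\|T\|_\cW&\preceq\tau^{5/2-l}\textstyle\prod\|f_i\|_*&&(l\ge3),\label{eq:m4}\\
\|\bj(T)\|_{L^2}&\preceq\tau^{3-l}\textstyle\prod\|f_i\|_{L^2}&&(l\ge4),\label{eq:m5}\\
\|\bj(XY)\|_{L^2}&\preceq\|X\|_2\|Y\|_2 .\label{eq:m6}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:KS}, the functions which are not rough lie in $W^{4,\infty}$. By interpolation and
duality they are bounded for the norms $\|E^r\cdot\|$, $|r|\le4$, and $\|w\,\cdot\|$, uniformly in $\mu$.
By~\eqref{eq:mellin}, $T$ is an absolutely convergent superposition of products containing
$E^{-1}$ to the total power $l$. Up to four of these powers can be moved across the smooth
factors, and the others can be bounded by powers of $\tau^{-1}$. This
proves~\eqref{eq:m1}--\eqref{eq:m3} when $X$ is the rough factor.

Now let the rough factor be a function $f$, with $\|f\|_*=\|f\|_{H^r}$. Write each product as
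$Y_1fY_2$, where $Y_k$ contains the power $l_k$ of $E^{-1}$. Taking $c=3/4$ in~\eqref{eq:mellin}
ensures that $r':=(1-l_1)_+\le r$. By taking adjoints, it suffices to treat weights
placed on the left.

For~\eqref{eq:m1}--\eqref{eq:m3}, let $g\in\mathcal O$ act on all arguments other than $f$, and
apply Sobolev's inequality in $g$ to the resulting Hilbert space valued function. This
puts at most four derivatives on those arguments. By covariance we can then transfer
the action of $g$ to $f$. So it suffices to prove the estimates in quadratic mean over the
translates $f_g$, $g\in\mathcal O$. By~\eqref{eq:avg}, the map $\psi\mapsto(f_g\psi)_g$ is bounded from $H^k$ to
$L^2(\mathcal O;H^k)$ by $C\|f\|_{H^k_\ul}$, for $k=0,1$. By interpolation it is bounded for the norm
$\|w\,\cdot\|$ by $C\|f\|_{H^1_\ul}$, and for the norm $\|E^{r'}\cdot\|$ by $C\|f\|_{H^{r'}}$. We apply this to the
columns of $X$ or $Y_2X$. In~\eqref{eq:m3} we use that $l_2\ge r'$.

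For~\eqref{eq:m4}, moving powers of $E$ reduces $\|ET\|_2$ to $\tau^{3-l}\|E^kfE^{-k-2}\|_2$ with
$-2\le k\le r$. For $k\le0$, \eqref{eq:KSS} bounds the last norm by $C\tau^{-1/2}\|f\|_{L^2}$. For $k=1$,
Leibniz' rule gives $C\tau^{-1/2}\|f\|_{H^1}$. We interpolate for $0<k<1$.

For~\eqref{eq:m5}, cyclicity bounds the trace in~\eqref{eq:jX} by
\[
C\tau^{4-l}\|E^{-k'}\slashed bE^{-k}\|_2\,\|E^{-k}fE^{-k'}\|_2,\qquad k,k'\ge0,\quad k+k'=2,
\]
times the norms of the smooth factors. We conclude by~\eqref{eq:KSS}. The limit exists
because $\ee^{-tD^2}\to1$ strongly.

Finally, $|(XY)(y,y)|\le\|X(y,\cdot)\|_{L^2}\|Y(\cdot,y)\|_{L^2}$. Sobolev's inequality on $\mathcal O$
and~\eqref{eq:avg} bound either factor uniformly in $y$, at the cost of four Lorentz
derivatives. This proves~\eqref{eq:m6}.
\end{proof}

\subsection{A smoothing estimate for pairs}

A kernel in $\cW$ need not have a restriction to the diagonal. For the amplitude of an
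electron-positron pair, the restriction exists after integration in time, because the
two particles move apart.

\begin{lemma}\label{lem:smooth}
Let $\mathcal I=[\eta_0,\eta_1]$ have length at most $1$, and let $i\dot X=\pm\Omega X+G$ on $\mathcal I$. Then
$(\ee^{-tD^2}X)(y,y)$ converges in $L^2(\mathcal I\times\Hy)$ as $t\to0$, and the limit satisfies
\[
\|X(y,y)\|_{L^2(\mathcal I\times\Hy)}\lesssim\|X(\eta_0)\|_\cW+\|G\|_{L^1(\mathcal I;\cW)} .
\]
\end{lemma}

\begin{proof}
It suffices to prove the estimate for smooth kernels, since $\ee^{-tD^2}$ commutes with
$\Omega$. The norms $\cW$ at different times of $\mathcal I$ are comparable.

\emph{The scalar case.} We first replace $|D|$ by $\kk$, and denote the corresponding operators
by $K_0,E_0,w_0$. Let $\Theta=\int_{\eta_0}^\eta E_0$. By Duhamel's formula and duality, we must bound
$\int_{\mathcal I}\ee^{i\Theta}f(\eta)\ee^{i\Theta}d\eta$ in the dual of $\cW$ by $\|f\|_{L^2L^2}$. The spectral density of $\kk$ has
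kernel $\lambda\sin(\lambda d)/(2\pi^2\sinh d)$. The square of the dual norm is therefore
\begin{equation}\label{eq:dual}
\iint\frac{\langle f_{\lambda\lambda'},C_{\lambda\lambda'}f_{\lambda\lambda'}\rangle}{w_0(\lambda)^2+w_0(\lambda')^2}\,d\lambda\,d\lambda',\qquad
f_{\lambda\lambda'}=\int_{\mathcal I}\ee^{i\Theta(\lambda)+i\Theta(\lambda')}f\,d\eta,
\end{equation}
where $C_{\lambda\lambda'}$ has kernel $\lambda\lambda'\sin(\lambda d)\sin(\lambda'd)/(4\pi^4\sinh^2d)$. We compute its spherical
transform from $\int_0^\infty\sin(cx)/\sinh x\,dx=\frac\pi2\tanh\frac{\pi c}2$, and find
\begin{gather*}
C_{\lambda\lambda'}=\frac{\lambda\lambda'}{8\pi^2}\big(h_\kk(\lambda-\lambda')-h_\kk(\lambda+\lambda')\big),\\
h_k(x)=\frac{\tanh\frac\pi2(k+x)+\tanh\frac\pi2(k-x)}k .
\end{gather*}
Here $h_k\ge0$ and $\int_\R h_k=4$ for every $k$. By the spectral theorem and symmetry, it is
enough to show, for fixed $x=\lambda-\lambda'\ge0$ and scalar $f(\eta)$, that
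\[
\int_x^\infty\frac{\lambda\lambda'}{w_0(\lambda)^2}|f_{\lambda\lambda'}|^2d\lambda\lesssim\|f\|_{L^2(\mathcal I)}^2 .
\]
Take as new variable the value $\omega$ of $E_0(\lambda)+E_0(\lambda-x)$ at time $\eta_0$. We have
$d\omega/d\lambda\ge\lambda/E_0\ge\lambda\lambda'/w_0^2$. Consider the phases for two values $\omega_1,\omega_2$. The identity
\[
E_0(\lambda_1)-E_0(\lambda_2)=\frac{\lambda_1^2-\lambda_2^2}{E_0(\lambda_1)+E_0(\lambda_2)}
\]
shows that the first $\eta$-derivative of their difference has size comparable to
$|\omega_1-\omega_2|$, and that the higher ones are $O(|\omega_1-\omega_2|)$. With a smooth cut-off of unit
width around $\mathcal I$, two integrations by parts bound the $TT^*$ kernel by
$C(1+|\omega_1-\omega_2|)^{-2}$. Schur's test then bounds~\eqref{eq:dual}.

\emph{The spinor case.} In the frame~\eqref{eq:frame}, $\|w\,\cdot\|$ and $\|w_0\cdot\|$ are equivalent by
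interpolation, and $E(E-E_0)+(E-E_0)E_0=\mathsf L$. As in~\eqref{eq:mellin},
\[
E-E_0=\int E^{-\frac12+it}\,\mathsf L\,E_0^{-\frac12-it}\varphi(t)\,dt .
\]
The operators $K^{-1/2}\mathsf LK_0^{-1/2}$ and $K^{1/2}\mathsf LK_0^{-3/2}$ are bounded. So $E-E_0$ is bounded
on $L^2$ and on the domain of $w$, uniformly in $\mu$. We move the terms containing $E-E_0$
into the source and apply the scalar estimate to each matrix entry.
\end{proof}

We measure pair amplitudes by
\[
\tn X=[\tau^{-\kappa}X]_{L^2\cW,0}+[\tau^{-\kappa}X]_{L^\infty\cW,\frac12}.
\]

\begin{cor}\label{cor:duh}
Let $i\dot u=[\beta E,u]+G$ and $u(0)=0$.

\noindent$(i)$ If $v$ is obtained from $u_\od$ by applying coefficients and $l$ divisors, then
\[
\tn u+[\tau^{l-\kappa}v(y,y)]_{L^2L^2,0}\lesssim[\tau^{-\kappa}G]_{L^2\cW,\frac12}.
\]

\noindent$(ii)$ Let $G$ be the off-diagonal part of a monomial of degree $1$ and order $2$ in $f$.
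Then $\tn u\lesssim[\tau^{-\kappa}f]_{L^2L^2,\frac12}$. Moreover, the solution $u_{\mathcal I}$ which vanishes at the
left end of an interval $\mathcal I$ of length at most $1$ satisfies
\begin{equation}\label{eq:input}
\sup_{\mathcal I}\|\Omega u_{\mathcal I}\|_2\lesssim\|f\|_{L^2(\mathcal I\times\Hy)} .
\end{equation}
\end{cor}

\begin{proof}
The free flow from $\eta'$ to $\eta$ has norm at most $\ee^{(\eta-\eta')/2}$ in $\cW$. So
Lemma~\ref{lem:time} bounds $\tn u$ in $(i)$.

On the two off-diagonal blocks, $[\beta E,\cdot]=\pm\Omega$. Coefficients and $\tau$ times divisors
commute with $\Omega$, and they are bounded on $\cW$ together with their $\eta$-derivatives. So
Lemma~\ref{lem:smooth} applies after these operations. Write $v=\int v^{\eta'}d\eta'$ by Duhamel's
formula. Summing over unit intervals gives
\[
\int_{\eta'}^\infty\ee^{-(1+\delta)(\eta-\eta')}\tau^{2l}\|v^{\eta'}(y,y)\|_{L^2}^2\,d\eta\lesssim\|G(\eta')\|_\cW^2 .
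\]
Now apply the Cauchy-Schwarz inequality in $\eta'$, with $\int k_n^2\,\ell_n(\eta')\,d\eta'\lesssim1$ and
$c=\delta/2$. This proves $(i)$.

For~\eqref{eq:input}, pair $\Omega u_{\mathcal I}(\eta_1)$ with $Y(\eta_1)$, where $Y$ is an off-diagonal free
solution with $\|Y\|_2=1$. The result is $\int\tr(fX^*)\,d\eta$, where $X$ is obtained from
$\Omega(\eta_1)Y$ by coefficients and two divisors. Since $w\le E$, Lemma~\ref{lem:smooth} gives
$\|X(y,y)\|_{L^2L^2}\lesssim1$. This proves~\eqref{eq:input}. Summing over intervals, we get
\[
\|u(\eta)\|_\cW^2\lesssim\int_0^\eta\ee^{(1+\delta)(\eta-\eta')}\|f(\eta')\|_{L^2}^2\,d\eta' ,
\]
and the bounds of Lemma~\ref{lem:time} give the estimate on $\tn u$.
\end{proof}

\section{Proof of Theorem~\ref{thm:nl}}\label{sec:nl}

Let $a$ be smooth, with $\eps=\|a\|_\cX$ small. All the quantities below are power series in
$a$. We write $X=O_\theta(\tau^c)$ in $\mathfrak h$ if the term of degree $p$ is a $p$-linear map bounded
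by $(C\eps)^p$ in the norm $[\tau^{-c}\,\cdot\,]_{L^2\mathfrak h,\theta}$. For currents, $\mathfrak h=L^2$. Estimates with $\preceq$
are converted into such bounds by Lemma~\ref{lem:prod}, which we use without further
mention. Passing from $L^\infty$ to $L^2$ in time costs a factor $\tau^\delta$.

\subsection{A normal form}

After conjugation by $U$, the Hamiltonian is $\beta E+\cV$ with $\cV=U^*\slashed aU$. Let
$\cR X=\beta\Omega^{-1}X_\od$, so that $[\beta E,\cR X]=\cR[\beta E,X]=X_\od$. A further conjugation by
$\ee^S$ gives
\begin{equation}\label{eq:W}
\beta E+W=\sum_{k\ge0}\frac{{\rm ad}^k(\beta E+\cV)}{k!}-i\sum_{k\ge0}\frac{{\rm ad}^k\dot S}{(k+1)!},\qquad{\rm ad}\,X=[X,S].
\end{equation}
We take the anti-self-adjoint operator $S=S_1+S_2+S_3$, where $S_k$ has order $k$ and
\[
S_1=-\cR\cV,\qquad S_2=-\cR T_1,\qquad S_3=-\cR(T_2-\sigma).
\]
Each $[\beta E,S_k]$ is then a sum of monomials of order $k-1$. Here $T_k$ is the sum of the
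terms of order $k$ in~\eqref{eq:W} other than $[\beta E,S_{k+1}]$. For instance,
$T_1=[\cV-\frac12\cV_\od,S_1]-i\dot S_1$. The operator $\sigma=\partial_\eta(\cR\dot S_1)$ is the part of $T_2$
which is linear in $a$. We keep it, because removing it would require a third time
derivative of $a$. We obtain
\begin{equation}\label{eq:Wsplit}
W=\cV_\dg+W',\qquad W_\od=\sigma+R .
\end{equation}
The monomials of $W'$ have order at least $1$. Those of $R$ have order at least $3$ and
degree at least $2$.

Let $q$ be the total number of time derivatives on the factors $a$ of a monomial. The
following properties are immediate from the recursion.
\begin{itemize}
\item In $\ee^{\pm S}$ we have $p+q\le l$. No factor $\ddot a$ occurs, and $\dot a$ lies under at least
two divisors.
\item In $W$ we have $p+q\le l+1$. At most one factor $\ddot a$ occurs, and $\partial_\eta^ka$ lies under at
least $k$ divisors.
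\item There are at most $C^p$ monomials of degree $p$, and $l\le3p$.
\end{itemize}
By~\eqref{eq:derived} and the definition of $\cX$, the product $\prod\|f_i\|_*$ contributes
\begin{equation}\label{eq:growth}
(C\eps)^p\tau^{p\delta+q/3}\ \text{ with loss }\tfrac12,\qquad
(C\eps)^p\tau^{(\frac14+\delta)(p+q)}\ \text{ with loss }0 .
\end{equation}
The first bound is in $L^2$ in time if $\ddot a$ occurs, and in $L^\infty$ otherwise. The second is
in $L^\infty$, and it concerns the monomials of $\ee^{\pm S}$ only.

\subsection{Estimate on the real pairs}

Define $\tQ$ by $U^*\gamma U=\ee^S(P_-+\tQ)\ee^{-S}$. Since $S(0)=0$ and $[W,P_-]=\beta W_\od$,
\begin{equation}\label{eq:Q}
i\partial_\eta\tQ=[\beta E,\tQ]+\beta\sigma+G,\qquad G=[W,\tQ]+\beta R,\qquad\tQ(0)=0 .
\end{equation}
Since $\gamma$ is a projector, we also have the identity (see~\cite{BBHS})
\begin{equation}\label{eq:proj}
\tQ_\dg=\beta\tQ^2 .
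\end{equation}
Write $\tQ=r+u$, where $r$ is generated by the source $\beta\sigma$ and $u$ by the source $G$.
Corollary~\ref{cor:duh}$(ii)$ gives $\tn r\lesssim\eps$. By~\eqref{eq:m4} and~\eqref{eq:growth},
\begin{equation}\label{eq:R}
R=O_{1/2}(\tau^{1/6+3\delta})\quad\text{in }\cW,
\end{equation}
the worst case being $l=3$ and $p=q=2$. By~\eqref{eq:m2} and~\eqref{eq:m3}, multiplication by
$W'$ contributes a factor $\tau^{\delta-2/3}$ in Hilbert-Schmidt norm and $\tau^{\delta-1/6}$ in $\cW$. For
$\cV_\dg$ we use~\eqref{eq:m1} and the first term of $\|a\|_\cX$, which does not grow. We put $X$ in
$L^\infty$ when $\ddot a$ occurs and in $L^2$ otherwise. This gives
\[
\big[\tau^{-\kappa}[W,X]\big]_{L^2\cW,\frac12}\lesssim\eps\tn X .
\]
By Corollary~\ref{cor:duh}$(i)$, the Neumann series for~\eqref{eq:Q} converges. Its sum is
$\tQ$, by uniqueness for this linear equation in the bounded operators. Thus
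\begin{equation}\label{eq:Qbound}
\tn\tQ\lesssim\eps,\qquad G=O_{1/2}(\tau^\kappa)\quad\text{in }\cW .
\end{equation}

\subsection{Decomposition of the current}

Let $S_{\rm lin}$ be the part of $S$ which is linear in $a$. The linear part of $U^*(\gamma-P)U$ is
$[S_{\rm lin},P_-]+r$. By~\eqref{eq:proj}, the rest is the sum of
\begin{align*}
\Gamma_1&=\ee^SP_-\ee^{-S}-P_--[S_{\rm lin},P_-],&\Gamma_2&=u_\od,\\
\Gamma_3&=\beta\tQ^2,&\Gamma_4&=\ee^S\tQ\ee^{-S}-\tQ .
\end{align*}
Since $\bj_\PV$ is odd in $a$, we may discard all terms of even degree before passing to the
limit in~\eqref{eq:jX}. We define $\cN(a)$ as the current of the odd part of
$\Gamma_1+\dots+\Gamma_4$, summed over the masses with the weights $c_j$. Only degrees $p\ge3$ occur.
We shall prove that
\begin{equation}\label{eq:goal}
\cN=O_0(\tau^\kappa),\qquad\vec\cN=g+\dot h,\qquad g,h=O_{1/2}(\tau^{-\nu}),\qquad h(0)=0 .
\end{equation}

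This implies $(i)$. Indeed, $\Pi\cN=h+(1+\partial_\eta)^{-1}(g-h)$, so the series converges in the
norm of $\cY$. The difference $\bj_\PV-\cN$ is linear in $a$, hence equal
to~\eqref{eq:linresp}. It follows that $\cN(a)$ is smooth, conserved and supported in $\cC$.
The series extends to a ball of $\cX$ by density.

\subsection{The polarization term}

Consider $\Gamma_1$. For its monomials with $p\ge3$ and $l\ge4$, \eqref{eq:m5}
and~\eqref{eq:growth} give a current which is both $O_0(\tau^{5\delta})$ and $O_{1/2}(\tau^{-1/2})$.

The monomials with $p=l=3$ are those built without any time derivative. They are
therefore the same as in the time-independent problem. There $\ee^S$ block-diagonalizes
$\beta E+\cV$ up to $O(\cV^4)$. So their sum is the cubic term of the negative spectral projector
of $\beta E+\cV$. Replacing $U$ by $U_0$, here and in~\eqref{eq:jX}, produces errors with an
additional factor $E^{-1}$. These obey~\eqref{eq:m5} with $l=4$. We are left with the current of
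\[
\frac1{2\pi}\sum_jc_j\int_\R\mathsf R_j(\slashed a\mathsf R_j)^3\,d\omega,\qquad\mathsf R_j=(D+m_j\tau\beta+i\omega)^{-1}.
\]

\begin{lemma}[The static cubic term]
The associated symmetric trilinear current has $L^2$ norm $\preceq\tau^{-1}\prod_{i=1}^3\|a_i\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $\lambda=(\tau^2+\omega^2)^{1/2}$. The proof of~\eqref{eq:m5} does not use covariance. It bounds the
current of a product with $l\ge4$ resolvents by $\lambda^{3-l}$, uniformly in the parameter $t$
of~\eqref{eq:jX}. Since $\sum c_j=0$, the integrand is $\tau$ times a sum of products with five
resolvents. By dominated convergence we may take the limit $t\to0$ at fixed $\omega$.

In the left-invariant frame, each $\slashed a_i$ is a sum of scalar functions times constant
matrices. Commute the scalar functions to the right. Each commutator creates one
gradient and a fifth resolvent, and so contributes $\lambda^{-2}\prod\|a_i\|_{H^1}$. What remains is
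the product of the three functions, times the diagonal of a left-invariant product of
four resolvents and constant matrices. That product is $\lambda^{-4}$ times a semiclassical
pseudodifferential operator of order $-4$, with parameter $\lambda^{-1}$. Its diagonal is the
integral of its principal symbol, up to $O(\lambda^{-2})$~\cite[Chs.~4, 14]{Zw}. All these errors
integrate in $\omega$ to $O(\tau^{-1})$.

Let $\mathsf r_j=(\al\cdot\xi+m_j\tau\beta+i\omega)^{-1}$. At a given point, the principal term is a multiple of
$\iint\sum_jc_j\tr_{\C^4}\slashed b\,\mathsf r_j(\slashed a\mathsf r_j)^3\,d\xi\,d\omega$. We have
\[
\det(\mathsf r_j^{-1}+\slashed a)=\big(|\xi-\vec a|^2+m_j^2\tau^2+(\omega-ia_0)^2\big)^2 .
\]
Differentiating the logarithm four times shows that the integrand is a fourth
derivative in $(\xi,\omega)$ of $\sum_jc_j\log(|\xi|^2+\omega^2+m_j^2\tau^2)$. By~\eqref{eq:PV}, this function is a
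symbol of order $-4$. So the integral vanishes.
\end{proof}

By~\eqref{eq:growth}, the cubic term obeys the same two bounds as the other monomials of
$\Gamma_1$.

\subsection{Growth of the pair current}

Corollary~\ref{cor:duh}$(i)$ and~\eqref{eq:Qbound} give $\bj(\Gamma_2)=O_0(\tau^\kappa)$. Since
$\|\tQ\|_2\le\tau^{-1/2}\|\tQ\|_\cW$, estimate~\eqref{eq:m6} gives $\bj(\Gamma_3)=O_0(\tau^{2\delta})$. Here the rough
factor is taken in $L^2$ in time. With $\Sigma_\pm=\ee^{\pm S}-1$, we have
\[
\Gamma_4=\Sigma_+\tQ+\tQ\Sigma_-+\Sigma_+\tQ\Sigma_- .
\]
By~\eqref{eq:trace},
\begin{equation}\label{eq:G4}
\|\bj(\Gamma_4)\|_{L^2}\lesssim\tau^{-1/2}\big(\|E\Sigma_+\tQ w\|_2+\|w\tQ\Sigma_-E\|_2+\|E\Sigma_+\tQ\Sigma_-E\|_2\big).
\end{equation}
By~\eqref{eq:m3} and~\eqref{eq:growth}, each factor $E\Sigma_+$ or $\Sigma_-E$ contributes $\tau^{1/4+\delta}$
without loss. So $\bj(\Gamma_4)=O_0(\tau^{1/4+2\delta})$. This proves the first claim
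in~\eqref{eq:goal}.

\subsection{Decay of the averaged current}

We start with $\Gamma_3$. It commutes with $\beta$, so its kernel has zero trace against $\al$. Its
spatial current therefore comes from terms containing $(U-1)\beta\tQ$ or $\tQ(U^*-1)$.
By~\eqref{eq:U-1} and~\eqref{eq:m6},
\[
\vec j(\Gamma_3)=O_{1/2}(\tau^{2\kappa-3/2}).
\]
This expresses that real particles come to rest in hyperboloidal coordinates.

The terms $\Gamma_2$ and $\Gamma_4$ oscillate. Applying $\cR$ to the equations for $u$ and $\tQ$ gives
\begin{align}
u_\od&=i\partial_\eta(\cR u)-i\dot\cR u-\cR G,\label{eq:ibp1}\\
\tQ_\od&=i\partial_\eta(\cR\tQ)-i\dot\cR\tQ-\cR(G+\beta\sigma).\label{eq:ibp2}
\end{align}
Set $\mathcal T(a,X)=[S_1,X]-\cR[\cV_\dg,X]$. Since $\cR[\cV_\dg,\tQ_\dg]=0$, formula~\eqref{eq:ibp1} yields
\begin{multline*}
\Gamma_2+\Gamma_4=i\big(\partial_\eta(\cR u)-\dot\cR u\big)-\cR(\beta R)-\cR[W',\tQ]\\
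+\big(\Gamma_4-[S_1,\tQ]\big)+[S_1,\beta\tQ^2]+\mathcal T(a,\tQ_\od).
\end{multline*}
We estimate all four components of the currents of these six terms, in order.
\begin{enumerate}
\item We move $\partial_\eta$ outside $U\cdot U^*$. By Corollary~\ref{cor:duh}$(i)$ with $l=1$, the current
is $g+\dot h$ with $g,h=O_{1/2}(\tau^{\kappa-1})$.
\item By~\eqref{eq:trace}, $\|\bj(\cR X)\|_{L^2}\lesssim\tau^{-1/2}\min\{\|wX\|_2,\|Xw\|_2\}$. With~\eqref{eq:R}, the
current is $O_{1/2}(\tau^{3\delta-1/3})$.
\item We use the same bound, with the weight on the side of $\tQ$, and~\eqref{eq:m2}. The
current is $O_{1/2}(\tau^{2\delta-2/3})$.
\item We argue as in~\eqref{eq:G4}. With loss $\frac12$, the factor $E\Sigma_+$ contributes $\tau^\delta$ and
$E(\Sigma_+-S_1)$ contributes $\tau^{\delta-2/3}$, and similarly on the right. The current is
$O_{1/2}(\tau^{3\delta-1/2})$.
\item By~\eqref{eq:m2} and~\eqref{eq:m6}, the current is $O_{1/2}(\tau^{3\delta-1})$.
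\item By~\eqref{eq:trace}, \eqref{eq:m2} and~\eqref{eq:m3},
\[
\|\bj(\mathcal T(a,X))\|_{L^2}\preceq\tau^{-1/2}\|a\|_{H^{1/4}}\|X\|_\cW .
\]
The same holds when a coefficient or a divisor is differentiated. We
insert~\eqref{eq:ibp2} and move $\partial_\eta$ outside. In $\cW$, the operators $\cR\tQ$, $\dot\cR\tQ$ and $\cR G$
are $O_{1/2}(\tau^{\kappa-1})$, and $\cR(\beta\sigma)$ is $O_{1/2}(\tau^{\kappa-1/2})$ by~\eqref{eq:m4}. The derivative $\dot a$
appears only in $\mathcal T(\dot a,\cR\tQ)$, where it costs $\tau^{1/3+\delta}$. So the current is $g+\dot h$ with
$g,h=O_{1/2}(\tau^{2\delta-1/2})$.
\end{enumerate}
All these exponents are below $-\nu$, and the functions $h$ vanish at $\eta=0$. This
proves~\eqref{eq:goal}, hence $(i)$.

\subsection{Scattering of the pairs}

Set $\gamma^{\rm ad}=U\ee^SP_-\ee^{-S}U^*$ and $Q=\gamma-\gamma^{\rm ad}$. By~\eqref{eq:KS} and~\eqref{eq:mellin}, we
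have $\|S\|\lesssim\eps/\tau$ and $\int_0^\infty\|W'\|\,d\eta\lesssim\eps$. Thus $\|\gamma^{\rm ad}-P\|\lesssim\eps/\tau$. Moreover
$\|Q\|_2=\|\tQ\|_2$, and~\eqref{eq:U-1} gives $\|Q-\tQ\|_2\lesssim\tau^{-1}\|\tQ\|_\cW\to0$.

Let $\cU$ be the unitary propagator of $\beta E+W$. By~\eqref{eq:Q},
\[
\cU^*\tQ\,\cU=-i\int_0^\eta\cU^*\beta(\sigma+R)\,\cU\,d\eta' .
\]
The norm $\|R\|_2$ is integrable by~\eqref{eq:R}. On a unit interval $\mathcal I$ we have
$\int_{\mathcal I}\|W\|\lesssim1$. So Duhamel's formula and~\eqref{eq:input} bound the Hilbert-Schmidt
norm of $\int_{\mathcal I}\cU^*\beta\sigma\,\cU$ by $C\eps\tau^{\kappa-1}$, and likewise on subintervals. Hence
$\|\tQ\|_2\lesssim\eps$, and $\cU^*\tQ\,\cU$ converges in Hilbert-Schmidt norm.

Let $\cU_\dg$ be the propagator of $\beta E+\cV_\dg$. Then $\cU_\dg^*\cU$ converges in norm. Since $\cV_\dg$
has norm $O(\eps)$ on $H^2$, we have $\|\cU_\dg\|_{H^2\to H^2}\lesssim\tau^{C\eps}$. By~\eqref{eq:U-1} and
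$\slashed a_\dg=a_0$,
\[
\|\beta E+\cV_\dg-\dot\vartheta\|_{H^2\to L^2}=\|\beta(E-\mu)+\cV_\dg-a_0\|_{H^2\to L^2}\lesssim\tau^{-1}.
\]
By Cook's argument $\ee^{i\vartheta}\cU_\dg$ converges strongly, and so does $\ee^{i\vartheta}\cU$. Therefore
$\ee^{i\vartheta}\tQ\ee^{-i\vartheta}$ and $\ee^{i\vartheta}Q\ee^{-i\vartheta}$ have a common limit $Q^\infty$ in Hilbert-Schmidt norm.

The operator $\ee^{i\vartheta}$ is a multiplication which commutes with $\beta$, and $\|(U-1)\beta\tQ\|_2$ and
$\|\tQ(U^*-1)\|_2$ tend to zero. So $j_0(\Gamma_3)\to\tr_{\C^4}[\beta(Q^\infty)^2](y,y)$ in $L^1(\Hy)$. This limit
is odd in $a$. Indeed, $Q^\infty$ is the norm limit of $\ee^{i\vartheta}(\gamma-P)\ee^{-i\vartheta}$, and charge
conjugation reverses $a$, $\beta$ and $\gamma-P$. All other contributions to $\cN_0$ were shown to be
of the form $g+\dot h$ with $g,h$ decaying. This proves $(ii)$.\qed

\begin{thebibliography}{99}
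\bibitem{BBHS} V. Bach, J.-M. Barbaroux, B. Helffer, H. Siedentop, \emph{On the stability of the relativistic electron-positron field}, Comm. Math. Phys. 201 (1999).
\bibitem{BM} W. Borrelli, U. Morellini, \emph{The Pauli-Villars-regularised Dirac field coupled to electromagnetic fields at thermal equilibrium}, arXiv:2601.16743.
\bibitem{CH} R. Camporesi, A. Higuchi, \emph{On the eigenfunctions of the Dirac operator on spheres and real hyperbolic spaces}, J. Geom. Phys. 20 (1996).
\bibitem{CHP} T. Chen, Y. Hong, N. Pavlovi\'c, \emph{Global well-posedness of the NLS system for infinitely many fermions}, Arch. Ration. Mech. Anal. 224 (2017).
\bibitem{CL} Y. Cho, K. Lee, \emph{The global dynamics for the Maxwell-Dirac system}, arXiv:2406.18887.
\bibitem{DDMS} D.-A. Deckert, D. D\"urr, F. Merkl, M. Schottenloher, \emph{Time evolution of the external field problem in QED}, arXiv:0906.0046.
\bibitem{FST} M. Flato, J. Simon, E. Taflin, \emph{Asymptotic completeness, global existence and the infrared problem for the Maxwell-Dirac equations}, Mem. Amer. Math. Soc. 127 (1997).
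\bibitem{GMMPS} S. Galanda, P. Meda, S. Murro, N. Pinamonti, G. Schmid, \emph{The semiclassical Einstein-Klein-Gordon system: asymptotic analysis of Minkowski spacetime}, arXiv:2604.01047.
\bibitem{GHLS} P. Gravejat, C. Hainzl, M. Lewin, \'E. S\'er\'e, \emph{Construction of the Pauli-Villars-regulated Dirac vacuum in electromagnetic fields}, Arch. Ration. Mech. Anal. 208 (2013), 603--665.
\bibitem{GLS} P. Gravejat, M. Lewin, \'E. S\'er\'e, \emph{Derivation of the magnetic Euler-Heisenberg energy}, J. Math. Pures Appl. 117 (2018).
\bibitem{GR} W. Greiner, J. Reinhardt, \emph{Quantum Electrodynamics}, 4th ed., Springer, 2009.
\bibitem{HLS} C. Hainzl, M. Lewin, C. Sparber, \emph{Existence of global-in-time solutions to a generalized Dirac-Fock type evolution equation}, Lett. Math. Phys. 72 (2005), 99--113.
\bibitem{HIS} S. Herr, M. Ifrim, M. Spitz, \emph{Modified scattering for the three dimensional Maxwell-Dirac system}, Ann. PDE 12 (2026), art. 14.
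\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. 162 (1966).
\bibitem{Kl} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{KM} S. Klainerman, M. Machedon, \emph{On the uniqueness of solutions to the Gross-Pitaevskii hierarchy}, Comm. Math. Phys. 279 (2008).
\bibitem{LM} E. Langmann, J. Mickelsson, \emph{Scattering matrix in external field problems}, J. Math. Phys. 37 (1996).
\bibitem{LS} M. Lewin, J. Sabin, \emph{The Hartree equation for infinitely many particles. II}, Anal. PDE 7 (2014).
\bibitem{MP} P. Meda, N. Pinamonti, \emph{Linear stability of semiclassical theories of gravity}, arXiv:2201.10288.
\bibitem{Mo} U. Morellini, \emph{Relativistic electrons coupled with Newtonian nuclear dynamics}, arXiv:2310.13501.
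\bibitem{MV} C. Mouhot, C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).
\bibitem{Ne} G. Nenciu, \emph{Linear adiabatic theory. Exponential estimates}, Comm. Math. Phys. 152 (1993).
\bibitem{PV} W. Pauli, F. Villars, \emph{On the invariant regularization in relativistic quantum theory}, Rev. Mod. Phys. 21 (1949).
\bibitem{SZ} J. Schlemmer, J. Zahn, \emph{The current density in quantum electrodynamics in external potentials}, arXiv:1501.05912.
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Za} J. Zahn, \emph{The renormalized locally covariant Dirac field}, arXiv:1210.4031.
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}
\end{document}
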